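\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\arrow}{\longrightarrow}
\newcommand{\db}{\overline\partial}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Lie}{\operatorname{Lie}}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}

\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:}\ }{\ $\blacksquare$\par\medskip}
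\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Holomorphic Anosov diffeomorphisms\\[1mm]
of complex codimension one.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\hspace{0.15\linewidth}
\begin{minipage}[t]{0.72\linewidth}
{\bf Abstract:} A holomorphic Anosov diffeomorphism whose stable or
unstable bundle has complex rank one is a linear automorphism of a
complex torus. This proves the conjecture of Ghys for all compact
complex threefolds. In complex dimension at least three, the same holds
for diffeomorphisms preserving only an almost complex structure.
\end{minipage}}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A diffeomorphism $f$ of a compact manifold $M$ is {\bf Anosov} if $TM$
is the sum of two invariant subbundles, of which one (the stable bundle
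$S$) is uniformly contracted and the other (the unstable bundle $U$) is
uniformly expanded. See Definition \ref{_Anosov_Definition_} for
details. Smooth Anosov diffeomorphisms have infinite-dimensional moduli.
Holomorphic ones are expected to be rigid. According to a conjecture
going back to \'E.~Ghys \cite{_Ghys_}, each of them is holomorphically
conjugate to an affine automorphism of a complex infra-nilmanifold.

Ghys proved this for surfaces. In higher dimension he studied the case
when $U$ is a complex line bundle. Assuming that $f$ has a dense orbit,
he obtained a {\it topological} conjugacy with an automorphism of a
torus (Theorem \ref{_Ghys_Theorem_}). This leaves two questions: whether
the dense orbit is needed, and whether the complex structure is the
linear one. On a threefold, one of $S$, $U$ is always a line bundle, so
these questions amount to the whole conjecture in dimension three.

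Here we answer both (Theorem \ref{_main_Theorem_}). If $S$ or $U$ has
complex rank one, then $M$ is a complex torus and $f$ is linear. Nothing
is assumed about recurrence, invariant volume, K\"ahler metrics or the
topology of $M$. In complex dimension at least three, even the
integrability of the complex structure is a consequence of the theorem.
The conjecture is not settled here when both bundles have rank at least
two (Remark \ref{_limits_Remark_}).

The proof occupies Sections
\ref{_estimate_Section_}--\ref{_group_Section_}. In Section
\ref{_estimate_Section_} we show that tensors of a certain type tend to
zero under the iterates of $f$. There is no a priori reason for them to
decay pointwise. However, they are dominated by the complex Jacobian,
whose $L^2$-norm is the same for all iterates, and so they decay in
$L^2$. For solutions of the Cauchy--Riemann equations this is enough,
and we deduce that both $S$ and $U$ are smooth.

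In Section \ref{_action_Section_} the same estimate gives a flat
connection on $TM/S$. From it we construct an action of $\C$ on $M$
which is tangent to $U$, preserves the complex structure, and is
rescaled by $f$. In Section \ref{_group_Section_} we prove that the
closure of this action is a compact group acting transitively.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Definitions}

Throughout, $M$ is a compact connected manifold without boundary, of
real dimension $2n$, and $J$ is an almost complex structure on $M$. All
these data, and all diffeomorphisms, are of class $C^\infty$. We regard
$TM$ as a complex vector bundle and fix a Hermitian metric on it. The
group of diffeomorphisms preserving $J$ is denoted by $\Aut(M,J)$. The
letter $C$ stands for positive constants which depend neither on the
point of $M$ nor on the number $m$ of iterations.

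\begin{definition}\label{_Anosov_Definition_}
A diffeomorphism $f$ of $M$ is {\bf Anosov} if there are a continuous
$Df$-invariant splitting $TM=S\oplus U$ and a number $0<\lambda<1$ with
\[
 \|Df^m|_S\|\leq C\lambda^m,\qquad \|Df^{-m}|_U\|\leq C\lambda^m
 \qquad (m\geq 0).
\]
\end{definition}

Both summands are non-zero, because the iterates of $f$ map $M$ onto
itself and so cannot decrease the volume everywhere. The bundle $S$
consists of all vectors $v$ with $Df^m v\to 0$, and $U$ is described in
the same way by $f^{-1}$. Hence, for $f\in\Aut(M,J)$, they are complex
subbundles.

\begin{definition}
An Anosov diffeomorphism $f\in\Aut(M,J)$ has {\bf complex codimension
one} if $S$ or $U$ has complex rank one. It is {\bf linear} if $(M,J)$
is isomorphic to a complex torus $\C^n/\Lambda$ in such a way that $f$
is induced by a $\C$-linear map of $\C^n$.
\end{definition}

\begin{example}
For $n\geq 2$, the polynomial $x^n-x^{n-1}-\dots-1$ has one root outside
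the unit circle and all other roots inside. Its companion matrix acts on
the $n$-th power of any elliptic curve as a linear Anosov diffeomorphism
of complex codimension one.
\end{example}

\subsection{The Cauchy--Riemann operator on the tangent bundle}

Identify $TM$ with $T^{1,0}M$. For vector fields $Y$ of type $(1,0)$ and
$Z$ of type $(0,1)$, put
\[ \db_Z Y:=[Z,Y]^{1,0}. \]
This expression is tensorial in $Z$ and satisfies the Leibniz rule in
$Y$. For integrable $J$ it is the usual holomorphic structure of $TM$.
To a smooth complex subbundle $E\subset TM$ we associate the tensor
\[
 \beta_E:\ T^{0,1}M\otimes E\arrow TM/E,\qquad
 \beta_E(Z,Y)=\db_ZY \bmod E.
\]
It is natural: $\beta_{g_*E}=g_*\beta_E$ for every $g\in\Aut(M,J)$.

We use the standard $L^p$ and Schauder theory for linear first order
operators with injective symbol. The operator $\db$ on functions is one
of them.

\subsection{The group of automorphisms}

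The following theorem is due to Bochner and Montgomery (\cite{_BM_}; see
also \cite{_Kobayashi_}, Chapter I, \S3).

\begin{theorem}\label{_BM_Theorem_}
A locally compact group acting continuously and effectively on a
connected manifold by diffeomorphisms is a Lie group, and its action is
smooth.
\end{theorem}

Boothby, Kobayashi and Wang \cite{_BKW_} proved that $\Aut(M,J)$ is a
Lie group. We need this specifically for the topology of uniform
convergence, so we include the argument. For integrable $J$ the
statement is classical.

\begin{proposition}\label{_Lie_Proposition_}
With the topology of uniform convergence, $\Aut(M,J)$ is a Lie group
acting smoothly on $M$.
\end{proposition}

\begin{pf}
Let $B_\delta$ be the set of $\psi\in\Aut(M,J)$ which move every point
by at most $\delta$. It is stable under inversion. We show that for
small $\delta$ it is bounded in every $C^j$-norm. Then it is compact by
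the Arzel\`a--Ascoli theorem, and Theorem \ref{_BM_Theorem_} applies.

Write $\psi(x)=\exp_x w(x)$, where $w$ is a smooth vector field and
$|w|\leq\delta$. In terms of the Levi-Civita connection,
$D\psi(v)=a(x,w)v+b(x,w)\nabla_v w$. The linear maps $a$, $b$ depend
smoothly on $(x,w)$ and equal the identity for $w=0$. The equation
$D\psi\circ J=J\circ D\psi$ takes the form
\begin{equation}\label{_w_Equation_}
 \nabla_{Jv}w-J_w\nabla_v w=c(x,w)v,
\end{equation}
where $J_w=b^{-1}Jb$ and $c$ are smooth in $(x,w)$, with $J_0=J$ and
$c(x,0)=0$. The operator $w\mapsto\nabla_{J(\cdot)}w-J\nabla w$ has
injective symbol. Therefore, for fixed $p>2n$,
\[ \|w\|_{W^{1,p}}\leq C\delta\,\|w\|_{W^{1,p}}+C\delta. \]
For small $\delta$ this bounds $w$ in $W^{1,p}$, hence in a H\"older
space $C^{0,\kappa}$. Now read \eqref{_w_Equation_} as a linear system
for $w$, with uniformly injective symbol. If $w$ is bounded in
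$C^{j,\kappa}$, so are the coefficients and the right hand side. The
Schauder estimates then bound $w$ in $C^{j+1,\kappa}$, and we conclude
by induction on $j$.
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity of holomorphic Anosov diffeomorphisms}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Earlier results}

The closest earlier result is the following.

\begin{theorem}[\cite{_Ghys_}]\label{_Ghys_Theorem_}
Let $f$ be a holomorphic Anosov diffeomorphism of a compact complex
manifold $M$.
\begin{description}
\item[(i)] If $M$ is a surface, then $f$ is linear.
\item[(ii)] If $U$ has complex rank one and $f$ has a dense orbit, then
$M$ is homeomorphic to a torus, and $f$ is topologically conjugate to a
linear automorphism of this torus.
\end{description}
\end{theorem}

We use only part (i), and only to include surfaces in Corollary
\ref{_holomorphic_Corollary_}. Two ingredients of our proof also come
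from \cite{_Ghys_}: the transverse holomorphic structure of the stable
foliation, and the invariant affine structure on the unstable curves. We
prove both again, since $J$ need not be integrable.

Cantat \cite{_Cantat_} proved the conjecture for projective manifolds
when both invariant foliations are holomorphic. In the smooth category,
there are rigidity theorems for Anosov diffeomorphisms with a smooth
splitting and an invariant connection \cite{_BL_}, and for those which
are uniformly quasiconformal on both bundles \cite{_KS_}. None of these
hypotheses is available a priori in our situation. For holomorphic
partially hyperbolic maps, see Xu and Zhang \cite{_XZ_}.\footnote{I also
recall an announcement by J.~Zhang on {\it transitive} holomorphic
Anosov diffeomorphisms in dimension five. I have not consulted it, and
nothing here depends on it.}

\subsection{The main result: complex codimension one implies linearity}

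\begin{theorem}\label{_main_Theorem_}
Let $(M,J)$ be a compact connected almost complex manifold of real
dimension $2n\geq 6$, and let $f\in\Aut(M,J)$ be an Anosov
diffeomorphism of complex codimension one. Then $J$ is integrable,
$(M,J)$ is a complex torus, and $f$ is linear.
\end{theorem}

Together with Theorem \ref{_Ghys_Theorem_} (i), this gives the first of
the following corollaries. The second holds because a splitting of a
bundle of rank three has a summand of rank one.

\begin{corollary}\label{_holomorphic_Corollary_}
Every holomorphic Anosov diffeomorphism of complex codimension one is
linear. In particular, it has a dense orbit and preserves a smooth
volume.
\end{corollary}

\begin{corollary}
Every Anosov diffeomorphism of a compact connected 6-manifold which
preserves an almost complex structure is linear. In particular, the
conjecture of Ghys holds for all compact complex threefolds.
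\end{corollary}

For the rest of the paper we keep the assumptions of Theorem
\ref{_main_Theorem_}. Replacing $f$ by $f^{-1}$ if necessary, we assume
that $U$ has complex rank one.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Decay of tensors in the mean}
\label{_estimate_Section_}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove the following.

\begin{proposition}\label{_smooth_Proposition_}
The bundles $S$ and $U$ are smooth and involutive. The leaves of the
foliation tangent to $S$ are simply connected.
\end{proposition}

For a real Anosov diffeomorphism of codimension one, an invariant volume
gives a pointwise inequality which makes both bundles $C^1$. This idea
is due to Hirsch and Pugh \cite{_HP_}. We have no invariant volume, and
use an integral inequality in its place. Put
\[ s_m(x):=\|Df^{-m}|_{S_x}\|,\qquad u_m(x):=\|Df^{-m}|_{U_x}\|. \]
The angle between $S$ and $U$ is bounded below, so
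$\|Df^{-m}_x\|\leq Cs_m(x)$.

\begin{lemma}\label{_L2_Lemma_}
$\|s_mu_m\|_{L^2(M)}\leq C\lambda^{(n-2)m}$.
\end{lemma}

\begin{pf}
The complex linear map $Df^{-m}|_{S_x}$ has $n-1$ singular values. The
largest is $s_m(x)$, and each of them is at least $C^{-1}\lambda^{-m}$.
Since $U$ is a line bundle, it follows that
\[ s_mu_m\leq C\lambda^{(n-2)m}\,\bigl|{\det}_\C Df^{-m}\bigr|. \]
The function $|\det_\C Df^{-m}|^2$ is the real Jacobian of a
diffeomorphism of $M$. Its integral equals $\Vol(M)$.
\end{pf}

\begin{corollary}\label{_decay_Corollary_}
Let $V$ be either $S$ or the trivial bundle $M\times\C$, and let
$\tau:\ TM\times U\arrow V$ be a continuous $\R$-bilinear bundle map.
Then $f^m_*\tau\to 0$ in $L^2$. In particular, if $\tau$ is
$f$-invariant, then $\tau=0$.
\end{corollary}

\begin{pf}
The action of $f^m$ on $V$ is bounded uniformly in $m\geq 0$. Hence
$|f^m_*\tau|\leq Cs_mu_m$. Apply Lemma \ref{_L2_Lemma_}, using
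$n\geq 3$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{_smooth_Proposition_}]
Let $(g,E,F)$ be one of the triples $(f,U,S)$ and $(f^{-1},S,U)$. Choose
a smooth complex subbundle $E_0$ complementary to $F$, for instance a
smooth approximation of $E$. It is the graph of a continuous bundle map
$B_0:\ E\arrow F$. The smooth bundle $E_m:=g^m_*E_0$ is the graph of
$Dg^m\circ B_0\circ Dg^{-m}$. This map has norm at most $C\lambda^{2m}$,
so $E_m\to E$ uniformly.

We first show that $\beta_{E_m}\to 0$ in $L^2$. The projections
$E_m\arrow E$ along $F$, the isomorphisms $F\arrow TM/E_m$, and their
inverses are bounded uniformly in $m$. They are compatible with $Dg$.
From $\beta_{E_m}=g^m_*\beta_{E_0}$ we obtain
\begin{equation}\label{_beta_Equation_}
 |\beta_{E_m}(x)|\leq C\,\|Dg^{-m}_x\|\cdot\|Dg^{-m}|_{E_x}\|\cdot
 \|Dg^{m}|_{F_{g^{-m}x}}\|.
\end{equation}
For $E=U$, the right hand side is at most $C\lambda^m s_m(x)u_m(x)$, and
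we apply Lemma \ref{_L2_Lemma_}. For $E=S$, the first norm is at most
$C\|Df^m|_{U_x}\|$. The last norm equals $\|Df^m|_{U_x}\|^{-1}$, because
$U$ is a complex line bundle. In this case the right hand side is at
most $C\lambda^m$.

Near a given point, choose a smooth frame $e_a,e'_b$ of $T^{1,0}M$ such
that the $e_a$ span $E$ at this point. In a fixed neighbourhood and for
large $m$, the bundle $E_m$ is spanned by vector fields
$e_a+\sum_bA^m_{ab}e'_b$. The matrices $A^m$ converge uniformly to the
continuous matrix $A$ which describes $E$. Using the $e'_b$ as a frame
of $TM/E_m$, we find that the matrix of $\beta_{E_m}$ is
\[ \db A^m-P(x,A^m). \]
Here $P$ is a polynomial of degree at most two in its second argument,
with smooth coefficients independent of $m$. Passing to the limit, we
get
\[ \db A=P(x,A) \]
in the sense of distributions. The right hand side is continuous, so
$A\in W^{1,p}_{loc}$ for $p>2n$. For such $p$ and for $j\geq 1$, the
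space $W^{j,p}_{loc}$ is an algebra. Therefore $A\in W^{j,p}_{loc}$
implies $A\in W^{j+1,p}_{loc}$. This shows that $E$ is smooth.

The Lie bracket now defines a $g$-invariant tensor
$\Lambda^2_\R E\arrow TM/E\cong F$. By invariance its norm is at most
$C\lambda^{3m}$ for every $m$. Hence it vanishes, and $E$ is involutive.

Finally, let $\ell$ be a smooth loop in a leaf of $S$. The length of
$f^m\circ\ell$ tends to zero. For large $m$ this loop lies in a single
plaque of a foliation chart, and so is contractible in its leaf.
Applying $f^{-m}$, we contract $\ell$.
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An action of $\C$ along the unstable leaves}
\label{_action_Section_}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proposition}\label{_action_Proposition_}
There are a smooth action $t\mapsto\phi_t$ of the group $\C$ on $M$ and
a number $\mu\in\C$, $|\mu|>1$, with the following properties.
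\begin{description}
\item[(i)] $\phi_t\in\Aut(M,J)$ and $f\phi_tf^{-1}=\phi_{\mu t}$ for all
$t\in\C$.
\item[(ii)] There is a subgroup $\Pi\subset\C$, spanning $\C$ over $\R$,
such that for every $t\in\Pi$ the maps $\phi_{\mu^mt}$ converge
uniformly to the identity as $m\to+\infty$.
\item[(iii)] There are subsets of $M$ of arbitrarily small diameter
which meet every orbit of the action.
\end{description}
\end{proposition}

We begin with the transverse geometry of the stable foliation. Consider
the complex line bundle $N:=TM/S\cong U$.

\begin{definition}
A {\bf transverse coordinate} is a smooth submersion $z$ from an open
subset of $M$ to $\C$ such that $\ker dz=S$ and $dz\circ J=i\,dz$.
\end{definition}

\begin{lemma}\label{_transverse_Lemma_}
Transverse coordinates exist near every point. Any two of them are
locally holomorphic functions of each other.
\end{lemma}

\begin{pf}
For a section $Y$ of $S$, the operator $Z\mapsto[Y,Z]\bmod S$ is well
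defined on sections of $N$. Its commutator with $J$ is a tensor
$B(Y)\in\End_\R(N)$, and $B$ is $f$-invariant. Since $Df^m$ acts
conformally on $N$, we have
\[ \|B(Y)\|=\|B(Df^mY)\|\leq C\lambda^m|Y|. \]
Thus $B=0$. This means that in a foliation chart the complex structure
of $N$ descends to the space of plaques. That space has real dimension
two, so it is a Riemann surface. The transverse coordinates are locally
the pull-backs of its holomorphic coordinates.
\end{pf}

A transverse coordinate $z$ defines a frame $\partial_z$ of $N$, dual to
$dz$. We call a complex connection $\nabla$ on $N$ {\bf adapted} if in
every transverse coordinate
\[ \nabla\partial_z=a\,dz\otimes\partial_z \]
for some continuous function $a$. A change of coordinate $z'=h(z)$
alters the connection form by $(h''/h')\,dz$, so it suffices to check
the condition in one atlas. Smooth adapted connections exist, by a
partition of unity. Two adapted connections differ by a section of
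$N^*=\Hom_\C(N,\C)$, and $f$ carries adapted connections to adapted
connections.

\begin{lemma}\label{_flat_Lemma_}
The bundle $N$ has a smooth, flat, $f$-invariant adapted connection. The
local parallel sections of $N^*$ are closed 1-forms.
\end{lemma}

\begin{pf}
Let $\nabla^0$ be a smooth adapted connection, and put
$\nabla^m:=f^m_*\nabla^0$. The section
$\nabla^{m+1}-\nabla^m=f^m_*(\nabla^1-\nabla^0)$ of $N^*$ has norm at
most $C\lambda^m$. Therefore $\nabla^m$ converges uniformly to an
$f$-invariant adapted connection $\nabla$, which is a priori only
continuous.

Let $a_m\,dz$ and $a\,dz$ be the local connection forms of $\nabla^m$
and $\nabla$. The curvature $R_m=da_m\wedge dz$ vanishes on $S\times S$,
so it is determined by its restriction to $TM\times U$. Since
$R_m=f^m_*R_0$, Corollary \ref{_decay_Corollary_} gives $R_m\to 0$ in
$L^2$. Hence $d(a\,dz)=0$ in the sense of distributions.

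Complete $z$ to a system of smooth coordinates $(z,y_1,\dots,y_{2n-2})$.
The last equation says that $\partial a/\partial y_j=0$ and
$\partial a/\partial\bar z=0$. By Weyl's lemma, $a$ is a holomorphic
function of $z$. Thus $\nabla$ is smooth and flat. The parallel sections
of $N^*$ are the forms $b(z)\,dz$ with $b$ holomorphic and $b'=ab$.
These forms are closed.
\end{pf}

Let $\pi:\ \tilde M\arrow M$ be the universal covering, $\Gamma$ its
deck group, and $\tilde f$ a lift of $f$. We keep the notation $S$, $U$,
$N$ for the lifted bundles. By Lemma \ref{_flat_Lemma_}, a non-zero
parallel section of $N^*$ on $\tilde M$ has the form $d\zeta$, where
$\zeta:\ \tilde M\arrow\C$ is a submersion with $\ker d\zeta=S$. Such a
section is unique up to a constant factor. Hence there are constants
$\mu,\chi(\gamma)\in\C^*$ and $\rho(\gamma)\in\C$ with
\begin{equation}\label{_holonomy_Equation_}
 \tilde f^*d\zeta=\mu\,d\zeta,\qquad
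 \zeta\circ\gamma=\chi(\gamma)\zeta+\rho(\gamma)\quad(\gamma\in\Gamma).
\end{equation}
For $t\in\C$, let $X_t$ be the section of $U$ with $d\zeta(X_t)=t$. By
Proposition \ref{_smooth_Proposition_}, it is a smooth real vector field
on $\tilde M$. We have $\tilde f_*X_t=X_{\mu t}$ and
$\gamma_*X_t=X_{\chi(\gamma)t}$.

\begin{lemma}\label{_complete_Lemma_}
The fields $X_t$ commute and are complete. The fibres of $\zeta$ are
connected, and $\chi=1$.
\end{lemma}

\begin{pf}
The bracket $[X_t,X_{t'}]$ lies in $U$ and is annihilated by $d\zeta$.
Therefore it is zero.

Over an evenly covered ball in $M$, the fields $X_t$ give a real
two-dimensional space of vector fields, the same for all sheets. Its
non-zero elements vanish nowhere. On a smaller closed ball, the supremum
norm of such a field is therefore bounded by a constant times its norm
at any one point. Since $M$ is compact, we obtain $\varepsilon>0$ with
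the following property: if $|X_t(x)|\leq\varepsilon$, then the
trajectory of $X_t$ through $x$ is defined on $[-1,1]$.

For arbitrary $x$ and $t$, the vector
\[ X_{\mu^{-m}t}(\tilde f^{-m}x)=D\tilde f^{-m}X_t(x) \]
tends to zero. So for large $m$ the trajectory of $X_{\mu^{-m}t}$
through $\tilde f^{-m}x$ is defined on $[-1,1]$. Its image under
$\tilde f^m$ is the trajectory of $X_t$ through $x$. As $x$ was
arbitrary, $X_t$ is complete.

Let $\tilde\phi_t$ be the time one map of $X_t$. These maps form an
action of $\C$, and $\zeta\circ\tilde\phi_t=\zeta+t$. With
$L:=\zeta^{-1}(0)$, the map
\begin{equation}\label{_product_Equation_}
 \C\times L\arrow\tilde M,\qquad (t,y)\mapsto\tilde\phi_t(y)
\end{equation}
is a diffeomorphism. Hence each fibre of $\zeta$ is connected, and is a
leaf of $S$.

Suppose that $\chi(\gamma)\neq 1$. Then the affine map in
\eqref{_holonomy_Equation_} has a fixed point in $\C$, so $\gamma$
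preserves a fibre of $\zeta$. This fibre is a connected covering of a
leaf of $S$ in $M$, which is simply connected by Proposition
\ref{_smooth_Proposition_}. Thus $\pi$ is injective on the fibre. It
follows that $\gamma=1$, a contradiction.
\end{pf}

\begin{pf}[Proof of Proposition \ref{_action_Proposition_}]
Since $\chi=1$, the form $d\zeta$ descends to a closed form $\alpha$ on
$M$. The fields $X_t$ descend as well, and $\tilde\phi_t$ induces an
action $\phi_t$ on $M$ with $f\phi_tf^{-1}=\phi_{\mu t}$. On the compact
manifold $M$, the norm $|X_t|$ is comparable with $|t|$. As $f$ expands
$U$, we get $|\mu|>1$.

{\bf (i)} It remains to show that $\Lie_{X_t}J=0$. Every vector of $U_x$
equals $X_t(x)$ for a unique $t$, so we may define an $\R$-bilinear
bundle map
\[
 \tau:\ TM\times U\arrow TM,\qquad \tau(v,X_t(x)):=(\Lie_{X_t}J)(v).
\]
It is $f$-invariant, because $f_*J=J$ and $f_*X_t=X_{\mu t}$. From
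$\alpha\circ J=i\alpha$ and $\Lie_{X_t}\alpha=0$ we get
$\alpha\circ\Lie_{X_t}J=0$. Hence $\tau$ takes values in $S$. By
Corollary \ref{_decay_Corollary_}, $\tau=0$.

{\bf (ii)} Let $\Pi:=\rho(\Gamma)$ be the group of periods of $\alpha$.
If $\Pi$ were contained in a real line, the form
$\operatorname{Re}(c\alpha)$ would be exact for some $c\neq 0$. This is
impossible, since this form has no zeros and $M$ is compact.

Fix $t=\rho(\gamma)\in\Pi$. The diffeomorphism
$h:=\gamma^{-1}\circ\tilde\phi_t$ preserves every fibre of $\zeta$. By
\eqref{_product_Equation_} and the connectedness of $L$, the distance
from $x$ to $h(x)$, measured inside the fibre, is bounded on compact
subsets of $\tilde M$. Take a compact subset which projects onto $M$. We
find that every $x\in M$ is joined to $\phi_t(x)$ by a path tangent to
$S$, of length at most some constant $\ell_t$. Apply $f^m$ to these
paths. It follows that $\phi_{\mu^mt}=f^m\phi_tf^{-m}$ moves every point
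by at most $C\ell_t\lambda^m$.

{\bf (iii)} By \eqref{_product_Equation_} and the compactness of $M$,
there is a compact set $K\subset L$ such that $\pi(K)$ meets every
orbit. Since $f$ permutes the orbits, $f^m(\pi(K))$ also meets every
orbit. The set $K$ has finite diameter in $L$, so the diameter of
$f^m(\pi(K))$ is at most $C\lambda^m$.
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The group of translations}
\label{_group_Section_}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $G$ be the closure of $\{\phi_t\mid t\in\C\}$ in $\Aut(M,J)$. By
Proposition \ref{_Lie_Proposition_}, it is a connected abelian Lie group
acting smoothly on $M$. It is normalized by $f$.

\begin{proposition}\label{_transitive_Proposition_}
The group $G$ is compact and acts simply transitively on $M$.
\end{proposition}

\begin{pf}
The quotient of $G$ by its maximal compact subgroup is a real vector
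space $W$. The action defines a continuous homomorphism $q:\ \C\arrow W$
with dense image. Thus $q$ is $\R$-linear and surjective. Conjugation by
$f$ induces a linear automorphism $T$ of $W$ with $Tq(t)=q(\mu t)$.
Since $|\mu|>1$ and $q$ is onto, $\|T^{-m}\|\to 0$.

For $t\in\Pi$, Proposition \ref{_action_Proposition_} (ii) gives
$q(\mu^mt)\to 0$. Letting $m\to\infty$ in
\[ q(t)=T^{-m}q(\mu^mt), \]
we obtain $q(t)=0$. As $\Pi$ spans $\C$, we have $W=0$. Thus $G$ is
compact.

Choose a $G$-invariant Riemannian metric on $M$. By Proposition
\ref{_action_Proposition_} (iii), the distance between any two
$G$-orbits is zero. The orbits are compact, so there is only one. An
abelian group acting transitively and effectively acts freely.
\end{pf}

\begin{pf}[Proof of Theorem \ref{_main_Theorem_}]
By Proposition \ref{_transitive_Proposition_}, an orbit map identifies
$M$ with the real torus $G$. Under this identification $J$ is invariant
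under translations. Therefore $J$ is integrable, and
$(M,J)\cong\C^n/\Lambda$ for a lattice $\Lambda$.

The diffeomorphism $f$ normalizes the group of translations, so it is
affine. Its linear part is $\C$-linear, since $f$ preserves $J$. It does
not have the eigenvalue $1$, since $f$ is Anosov. Hence $f$ has a fixed
point. Taking this point as the origin makes $f$ linear.
\end{pf}

\begin{remark}\label{_limits_Remark_}
Suppose that both $S$ and $U$ have complex rank at least two. Then the
right hand side of \eqref{_beta_Equation_} can grow exponentially, even
for linear automorphisms of tori. The argument above therefore gives no
information on the conjecture of Ghys in that case, which first occurs
in complex dimension four.
\end{remark}

\begin{thebibliography}{BKW}

\bibitem[BL]{_BL_} Y. Benoist, F. Labourie,
{\it Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable
et instable diff\'erentiables}, Invent. Math. {\bf 111} (1993),
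285--308.

\bibitem[BM]{_BM_} S. Bochner, D. Montgomery,
{\it Locally compact groups of differentiable transformations},
Ann. of Math. {\bf 47} (1946), 639--653.

\bibitem[BKW]{_BKW_} W. M. Boothby, S. Kobayashi, H. C. Wang,
{\it A note on mappings and automorphisms of almost complex manifolds},
Ann. of Math. {\bf 77} (1963), 329--334.

\bibitem[C]{_Cantat_} S. Cantat,
{\it Diff\'eomorphismes holomorphes Anosov},
Comment. Math. Helv. {\bf 79} (2004), 779--797.

\bibitem[G]{_Ghys_} \'E. Ghys,
{\it Holomorphic Anosov systems},
Invent. Math. {\bf 119} (1995), 585--614.

\bibitem[HP]{_HP_} M. Hirsch, C. Pugh,
{\it Stable manifolds and hyperbolic sets},
Proc. Sympos. Pure Math. {\bf 14}, Amer. Math. Soc., 1970, 133--163.

\bibitem[KS]{_KS_} B. Kalinin, V. Sadovskaya,
{\it On local and global rigidity of quasi-conformal Anosov
diffeomorphisms}, J. Inst. Math. Jussieu {\bf 2} (2003), 567--582.

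\bibitem[K]{_Kobayashi_} S. Kobayashi,
{\it Transformation groups in differential geometry}, Springer, 1972.

\bibitem[XZ]{_XZ_} D. Xu, J. Zhang,
{\it On holomorphic partially hyperbolic systems}, preprint, 2024.

\end{thebibliography}

\end{document}
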